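\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Monodromy at $l=p$ for $p$-adic automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend local-global compatibility at $l=p$, including the monodromy
operator, from conjugate self-dual cusp forms to $p$-adic eigenforms on definite
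unitary groups. The eigenform is assumed classical at the place under
consideration, and may be of finite slope and arbitrary $p$-adic weight at the
other places above $p$. Its Galois representation need not be geometric or pure.
Under the Taylor--Wiles hypothesis, we show that the local component of the
eigenform has the same Jordan--H\"older factors as the standard module of
the Weil--Deligne representation, and so determines the monodromy operator. In
the non-critical semistable case with distinct Frobenius eigenvalues, we determine
the local component up to isomorphism, with no residual hypothesis. The main
local result is the normality of the trianguline variety at general points where two
components of a semistable deformation space meet.
\end{abstract}

\section{Introduction}

Caraiani \cite{C} proved local-global compatibility at $l=p$, with monodromy, for
regular algebraic, conjugate self-dual cusp forms. Here we prove it for $p$-adic
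eigenforms which need only be classical at one place.

\begin{thm}\label{main}
Let $n\geq2$, let $L$ be a CM field, and let $G$ be a definite unitary group in $n$
variables attached to $L$, as in Section 2. Let $y$ be a place of $L$ above $p$. Let
$f$ be a $p$-adic eigenform on $G$ such that
\begin{itemize}
\item $f$ is classical at $y$, of any weight and level;
\item at each of the other places above $p$, $f$ is either classical or of finite slope.
\end{itemize}
Let $\rho_f:G_L\to GL_n(\Qpbar)$ be its Galois representation, and let $\pi_f$ be the
smooth representation of $GL_n(L_y)$ on its eigenspace. Assume that
\[
p>2,\qquad \zeta_p\notin L,\qquad \bar\rho_f(G_{L(\zeta_p)})\text{ is adequate.}\tag{TW}
\]
Then $\rho_f|_{G_{L_y}}$ is de Rham, and $\pi_f$ has finite length and the same
irreducible subquotients as the standard module $I(WD(\rho_f|_{G_{L_y}})^{F-ss})$. In
particular, up to isomorphism $\pi_f$ has a unique irreducible subquotient $\Pi_y$ of
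least monodromy, and
\[
WD(\rho_f|_{G_{L_y}})^{F-ss}\simeq\cL(\Pi_y).
\]
\end{thm}

Here $\cL$ is the local Langlands correspondence, normalized as in \cite{C} and
transported to $\Qpbar$ by a fixed isomorphism $\Qpbar\simeq\mathbb{C}$. The standard
module $I(W)$ is the induced representation with Langlands quotient $\cL^{-1}(W)$. We
measure the monodromy of a parameter by $\sum_{j\geq1}\rk N^j$. Adequacy is meant in the
sense of \cite{Th}.

If $f$ is classical at every place above $p$, then $\pi_f$ is a sum of copies of the local
component of a cusp form, and the conclusion is Theorem 1.1 of \cite{C}. That theorem needs
no residual hypothesis, and we use it throughout. Its proof, like that of
\cite{TY}, identifies the monodromy operator through purity. For $p$-adic eigenforms there
is no purity. The Frobenius eigenvalues at $y$ vary continuously in families, so $I(W)$ may
become reducible, and $N$ may degenerate at special points of a family.

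Under a local hypothesis we obtain more, and (TW) can be dropped.

\begin{thm}\label{second}
Let $f$ be as in Theorem \ref{main}, but in place of (TW) assume only that $\rho_f$ is
irreducible. Suppose that $\rho_f|_{G_{L_y}}$ is semistable, that its Frobenius eigenvalues
are distinct, and that every Frobenius-stable complete flag is transverse to the Hodge
filtration at every embedding of $L_y$. Then, for some $m\geq1$,
\[
\pi_f\simeq I(WD(\rho_f|_{G_{L_y}}))^{\oplus m}.
\]
In particular, every irreducible subrepresentation of $\pi_f$ is generic.
\end{thm}

The expectation that standard modules govern the $p$-adic theory is due to Breuil and
Schneider \cite{BS}; see also \cite{EH}. For $GL_2$ over $\mathbb{Q}$ it is part of Emerton's
local-global compatibility \cite{E3}. For $GL_n$, the locally algebraic vectors of patched
completed cohomology are computed in \cite{CEGGPS} and \cite{Py} at points of automorphic
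components where $W$ is generic, so that $I(W)$ is irreducible. At places away from $p$,
the degeneration of monodromy in families of forms on $GL_2$ is studied in \cite{Pa} and
\cite{Ne}. An upper bound for the monodromy operator follows from semicontinuity, as in
\cite{BC}. What is new in Theorem \ref{main} is the lower bound, which is a level lowering
statement at $p$. The last assertion of Theorem \ref{second} is a form of Ihara's lemma at
$p$. In another direction, A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have proved
compatibility at $l=p$, up to semisimplification, for classical cusp forms with no self-duality.

One expects the isomorphism of Theorem \ref{second}, with the Frobenius semisimplification of
the Weil--Deligne representation, whenever $\rho_f$ is irreducible. We do not prove this in
general. Nor do we address the semisimplicity of Frobenius.

To prove Theorem \ref{main} we find a family of eigenforms through $f$ along which the
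monodromy is constant. After patching, this amounts to showing that automorphy passes from
one component of a potentially semistable deformation space to any component that meets it.
Base change reduces us to the semistable case. There we let the weight at $y$ vary, and show
that the two components lie on a single branch of the trianguline variety. The use of local
irreducibility on a patched eigenvariety is the method of Breuil, Hellmann and Schraen
\cite{BHS2,BHS3}. Their points are crystalline and generic, whereas ours are never generic and
may have repeated Frobenius eigenvalues. Theorem \ref{second} rests on a variant of the
argument of Greenberg--Stevens and Colmez \cite{GS,Co}, at a point where the
$\mathcal{L}$-invariant is infinite.

The paper is organized as follows. Section 2 introduces the eigenvarieties and reduces
Theorem \ref{main} to the existence of a family with constant monodromy. Section 3 contains the
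local geometry. In Section 4 we move between components of a deformation space. The two
theorems are proved in Section 5.

\section{Eigenvarieties}

In this section we define $\pi_f$ and compare it with the local components of nearby classical
forms. Coefficients lie in a finite extension $E$ of $\Qp$, which we enlarge freely. Points are
$\Qpbar$-points, and irreducible components are geometric.

We first recall some facts about $GL_n(K)$, for $K/\Qp$ finite. Let $W$ be a Frobenius
semisimple Weil--Deligne representation. Its indecomposable summands are called its
\emph{segments}, and $I(W)$ is induced from the corresponding essentially square-integrable
representations. It has an irreducible generic socle \cite[\S4.3]{EH}. Write $W\preceq W'$ if
$W$ and $W'$ have the same underlying Weil representation and, for every irreducible Weil
representation $s$ and every $j$, the rank of $N^j$ on the $s$-isotypic part of $W$ is at most
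the corresponding rank for $W'$. These ranks determine $W$. By \cite{Z1,Z2},
\begin{equation}\label{zel}
\text{the irreducible subquotients of $I(W)$ are the $\cL^{-1}(W')$ with $W\preceq W'$.}
\end{equation}
We call $W$ \emph{generic} if $I(W)$ is irreducible, that is, if no two segments are linked. The
\emph{type} of $W$ is the isomorphism class of $(W|_{I_K},N)$. It determines the restriction of
$I(W)$ to $GL_n(\mathcal{O}_K)$. We call a compact open subgroup \emph{good} if the irreducible
representations with a vector fixed by it form a union of Bernstein components. The Iwahori
subgroup and the principal congruence subgroups of positive level are good.

Let $L^+\neq\mathbb{Q}$ be the maximal totally real subfield of $L$. We make the usual
assumptions:
\begin{itemize}
\item $L/L^+$ is unramified at all finite places, and the places above $p$ split in $L$;
\item $G/L^+$ is a unitary group for $L/L^+$, compact at infinity and quasi-split at all finite
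places;
\item the tame level $U^p=\prod U_v$ is sufficiently small, hyperspecial at the inert places, and
contained in $GL_n(\mathcal{O}_{L^+_v})$ at the split places.
\end{itemize}
Any cusp form as in \cite{C} descends to such a group after a soluble base change which does not
change $L_y$ \cite{La}. Let $S_p$ be the set of places of $L^+$ above $p$. Let $S\supset S_p$ be a
finite set of split places outside which $U_v$ is hyperspecial. For $v\in S$ we choose a place of
$L$ above $v$ and denote it by the same letter, so that $G(L_v^+)=GL_n(L_v)$. We take $y$ to be
one of these places.

Let $\hat S$ be the Banach space of continuous $E$-valued functions on
$G(L^+)\backslash G(\mathbb{A}^\infty_{L^+})/U^p$. Fix a subset $\Sigma\subset S_p$, an
irreducible $\Qp$-algebraic representation $\xi$ of $\prod_{v\in S_p\setminus\Sigma}GL_n(L_v)$, and
an open subgroup $U=\prod U_v$ of $\prod_{v\in S_p\setminus\Sigma}GL_n(\mathcal{O}_{L_v})$. Let
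$B_\Sigma\supset T_\Sigma$ be the upper triangular and diagonal subgroups of
$\prod_{v\in\Sigma}GL_n(L_v)$. The space of $p$-adic automorphic forms which have finite slope at
$\Sigma$ and are classical at $S_p\setminus\Sigma$ is Emerton's Jacquet module \cite{E1}
\[
J_{B_\Sigma}\bigl(\mathrm{Hom}_U(\xi,\hat S)^{\mathrm{an}}\bigr).
\]
An \emph{eigenform} $f$ is a system of eigenvalues occurring in this space for $T_\Sigma$ and for
the Hecke operators at the split places outside $S$. It has an associated semisimple Galois
representation $\rho_f$. If $y\notin\Sigma$, we define $\pi_f$ to be the union of the
$f$-eigenspaces as $U_y$ shrinks. This is an admissible smooth representation of $GL_n(L_y)$.

The dual of the Jacquet module is the space of sections of a coherent sheaf $\cM$ on the
eigenvariety. The fibre of $\cM$ at $f$ is dual to the $f$-eigenspace. Let $\cE$ be the Zariski
open part of the eigenvariety where the Galois representation is irreducible. Locally on $\cE$
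there is a family of representations interpolating the $\rho_z$. We use the following standard
properties.
\begin{enumerate}
\item[(E1)] The space $\cE$ is reduced. Locally on $\cE$, the sheaf $\cM$ is finite projective
over an affinoid open of the weight space at $\Sigma$. In particular $\cE$ has pure dimension
$\sum_{v\in\Sigma}n[L_v:\Qp]$, and $\cM$ has no embedded components.
\item[(E2)] The points whose eigenspace consists of classical forms are Zariski dense in every
Zariski open subset of $\cE$.
\item[(E3)] For $v\in\Sigma$, and for $z$ outside a nowhere dense analytic subset,
$\rho_z|_{G_{L_v}}$ is trianguline with parameter given by the character of $T_v$ at $z$.
\end{enumerate}
See \cite{Ch}, \cite{E2}, \cite[\S3]{BHS1} and \cite[\S\S6.3--6.4]{KPX}. The arguments there
apply to any $\Sigma$, because the dual of $\mathrm{Hom}_U(\xi,\hat S)$ is finite projective over
the Iwasawa algebra of a compact open subgroup at $\Sigma$, with $p$ inverted. In (E3) and below we
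suppress the fixed change of normalization between characters of $T_v$ and parameters of
triangulations.

For $y\notin\Sigma$ and $z\in\cE$, write $W_z=WD(\rho_z|_{G_{L_y}})^{F-ss}$ and let $N_z$ be its
monodromy operator. These are defined by the first part of the next proposition.

\begin{prop}\label{specialize}
Let $y\notin\Sigma$, let $U_y$ be good, and let $f\in\cE$.
\begin{enumerate}
\item For every $z\in\cE$, the representation $\rho_z|_{G_{L_y}}$ is potentially semistable of the
weight determined by $\xi$. For $z$ outside a nowhere dense analytic subset, $W_z$ is generic and
every constituent of the $z$-eigenspace is $I(W_z)^{U_y}$.
\item The representation $\pi_f$ has finite length, and its irreducible subquotients occur in
$I(W_f)$.
\item Suppose that $f$ lies on an irreducible component of $\cE$ on which
$\rk N_z^j\leq\rk N_f^j$ for all $z$ and $j$. Then every irreducible subquotient of $I(W_f)$
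occurs in $\pi_f$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cH$ be the Hecke algebra of $U_y$. At a point $z$ as in (E2), the base change $\Pi$ to
$GL_n(\mathbb{A}_L)$ is cuspidal, since $\rho_z$ is irreducible. So $\Pi_y$ is generic. By
\cite{C}, the eigenspace is a direct sum of copies of $\Pi_y^{U_y}=I(W_z)^{U_y}$. Being potentially
semistable of given weight and inertial type is a closed condition \cite{Ki}, and only finitely many
inertial types occur. This gives the first assertion, and it gives a family of Weil--Deligne
representations locally on $\cE$.

Let $Z$ be an irreducible component of $\cE$. On a finite normal irreducible cover $\tilde Z$, the
semisimplified Weil representations are sums of fixed irreducible representations twisted by
analytic families of unramified characters. Outside a nowhere dense analytic subset, these summands
are grouped into the segments of $W_z$ in a constant way. Let $W'_z$ be the sum of the segments given
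by this grouping, which makes sense for all $z\in\tilde Z$. Parabolic induction gives an analytic
family of representations whose member at $z$ has the same semisimplification as $I(W'_z)$. By (E2)
there is an integer $m\geq1$ such that
\begin{equation}\label{trace}
\mathrm{tr}(h\mid\cM_z)=m\cdot\mathrm{tr}(h\mid I(W'_z)^{U_y})\qquad(h\in\cH)
\end{equation}
wherever the pullback of $\cM$ is locally free; here $\cM_z$ is the fibre. Genericity of $W'_z$ is
an open condition. This proves (1).

Now suppose $f\in Z$, and let $\tilde f\in\tilde Z$ lie above $f$. Near $\tilde f$, decompose the
family of Weil representations according to the isotypic parts of its semisimplification at
$\tilde f$. On each part, the generic rank of $N^j$ is the corresponding rank for $W'_{\tilde f}$.
Rank is lower semicontinuous, so $W_f\preceq W'_{\tilde f}$. Under the hypothesis of (3) the total
ranks agree, and hence $W_f\simeq W'_{\tilde f}$.

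Choose a smooth germ of a curve mapping to $\tilde Z$, centred at $\tilde f$, on which
(\ref{trace}) holds generically. Let $\cM'$ be the pullback of $\cM$ to it, modulo torsion. Its
special fibre is a quotient of $\cM_f$. By (\ref{trace}) it has the character of
$m\cdot I(W'_{\tilde f})^{U_y}$. Since $U_y$ is good, this proves (3).

For (2), let $\pi$ be an irreducible subquotient of $\pi_f$, and shrink $U_y$ so that
$\pi^{U_y}\neq0$. Let $A$ be the completed local ring of $\cE$ at $f$, and $M$ the completed stalk
of $\cM$. The image of $A\otimes\cH$ in $\mathrm{End}_A(M)$ is finite over $A$. It therefore contains
an idempotent $e$ which is the identity on the simple module corresponding to $\pi$ and zero on the
other simple modules. Then $eM$ is a non-zero direct summand of $M$. By (E1), its support contains an
irreducible component of $\mathrm{Spec}\,A$. Choose $Z$, $\tilde f$ and the curve above this branch.
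Then $e$ is non-zero on the completion of $\cM'$, and hence on its special fibre. So $\pi$ occurs in
$I(W'_{\tilde f})$, and by (\ref{zel}) it occurs in $I(W_f)$. An admissible representation with
finitely many isomorphism classes of irreducible subquotients has finite length.
\end{proof}

To prove Theorem \ref{main} it remains to find a component as in (3). We look for it on the patched
eigenvariety.

Fix a residual representation $\bar\rho$ which satisfies (TW) and occurs in $\hat S$. For $v\in S$,
let $\fX_v^\square$ be the generic fibre of the framed deformation space of $\bar\rho|_{G_{L_v}}$.
Define reduced rigid spaces $X_v$ as follows.
\begin{itemize}
\item If $v\nmid p$, then $X_v=\fX_v^\square$.
\item If $v\in S_p\setminus\Sigma$, then $X_v\subset\fX_v^\square$ is the potentially semistable locus
of weight $\xi_v$, for the inertial types of the representations with a $U_v$-fixed vector.
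\item If $v\in\Sigma$, then $X_v$ is the trianguline variety $\Xtri\subset\fX_v^\square\times\cT$. Here
$\cT$ is the space of characters of $T_v$, and $\Xtri$ is the Zariski closure of the pairs $(r,\delta)$
with $r$ trianguline of regular parameter $\delta$ \cite[\S2]{BHS1}.
\end{itemize}
The patching construction of \cite{CEGGPS}, in the form given in \cite[\S3]{BHS1}, replaces the
$\bar\rho$-part of $\hat S$ by a Banach representation $\hat S_\infty$. It has actions of rings
$S_\infty\to R_\infty$. Here $S_\infty$ is a power series ring over $\mathcal{O}_E$, with augmentation
ideal $\mathfrak{a}$, and $R_\infty$ is a power series ring in $g$ variables over the completed tensor
product of the local deformation rings. The dual of $\hat S_\infty$ is finite projective over the
Iwasawa algebra with coefficients in $S_\infty$, with $p$ inverted, and $\hat S_\infty[\mathfrak{a}]$
is the $\bar\rho$-part of $\hat S$.

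Apply the same Jacquet module construction to $\hat S_\infty$. We obtain a coherent sheaf
$\cM_\infty$, whose support we call $\cZ$. The arguments of \cite[\S\S3--4.1]{BHS1} and
\cite[\S4]{CEGGPS} give the following, again for any $\Sigma$.
\begin{enumerate}
\item[(P1)] $\cZ$ is a union of irreducible components of the equidimensional space
$\prod_{v\in S}X_v\times\mathbb{U}^g$, where $\mathbb{U}$ is the open unit disc. We call these
components \emph{automorphic}.
\item[(P2)] The zero locus of $\mathfrak{a}$ in $\cZ$ is the $\bar\rho$-part of $\cE$. The ideal
$\mathfrak{a}$ is generated by $\dim\cZ-\dim\cE$ elements. If $\Sigma=\emptyset$, then $\cZ$ is the
generic fibre of a finite $S_\infty$-algebra.
\item[(P3)] There is a Zariski dense set of points of $\cZ$ whose eigenspace is locally algebraic at
$\Sigma$, and whose Galois representations at $\Sigma$ are crystalline and generic, with distinct
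Frobenius eigenvalues and non-critical refinement.
\end{enumerate}

\section{Local deformation spaces}

In this section $K/\Qp$ has degree $d$ and residue field of order $q$. We fix a residual
representation of $G_K$, with framed deformation space $\fX^\square$. We also fix regular Sen weights
$k_{1,\sigma}>\dots>k_{n,\sigma}$ in $\mathbb{Z}$, for $\sigma:K\to\Qpbar$. The cyclotomic character
$\varepsilon$ has weight $1$.

\subsection{Potentially semistable deformations}

Let $\fX\subset\fX^\square$ be the potentially semistable locus with these weights and a fixed inertial
type. When the inertial type is trivial we write $\fX^{\mathrm{st}}$. The Weil--Deligne representation of
$r\in\fX^{\mathrm{st}}$ is a triple $(V,\Phi,N)$ with $\Phi N\Phi^{-1}=q^{-1}N$. For each $\sigma$ it
carries a Hodge flag, well defined up to powers of $\Phi$. We say that $r$ is \emph{cyclic} if every
eigenspace of $\Phi$ is a line. We say that $r$ is \emph{general} if $\Phi$ has distinct eigenvalues and
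$WD(r)$ is generic.

\begin{lem}\label{pst}
\begin{enumerate}
\item The space $\fX$ is reduced, of pure dimension $n^2+dn(n-1)/2$. The locus where the Weil--Deligne
representation has a given type is smooth and locally closed, of this same dimension. Points with generic
$WD^{F-ss}$ are smooth points of $\fX$.
\item The space $\fX^{\mathrm{st}}$ is Cohen--Macaulay, and its general points form a dense Zariski open
subset.
\item Suppose that two irreducible components of $\fX^{\mathrm{st}}$ meet in codimension one. Then their
intersection contains a cyclic point at which every $\Phi$-stable complete flag is transverse to all the
Hodge flags.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[\S3.3]{Ki}, $\fX$ is formally smooth over the stack of Weil--Deligne representations equipped with
$d$ complete flags. So it suffices to prove the corresponding statements for the variety of framed
Weil--Deligne representations. This variety is a reduced local complete intersection of dimension $n^2$, and
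it is smooth at the points with generic Frobenius semisimplification \cite{BG}.

Fix the restriction to inertia and $N$, and let $H\subset GL_n$ be their common centralizer. The possible
Frobenius elements form a coset of $H$. So the locus of this type is a bundle over $GL_n/H$ with fibre $H$,
and it is smooth of dimension $n^2$. This proves (1). For trivial inertial type, the segments at a general
point of this locus are independent unramified twists. This proves (2).

For (3), take a codimension one component of the intersection. A dense open subset of it has constant type,
and it consists of non-generic points. So, inside the locus of this type, it is a component of the divisor
where two segments are linked. This divisor is pulled back from the reductive quotient of $H$. At a general
point of it, exactly one pair of segments $\Delta_1,\Delta_2$ is linked, and the other segments share no
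eigenvalue with these or with each other.

If $\Delta_1$ and $\Delta_2$ do not overlap, then $\Phi$ has distinct eigenvalues. If they overlap, then after
possibly exchanging them there is a map of Weil--Deligne representations $h:\Delta_1\to\Delta_2$ whose image is
the overlap. The element $1+h$ lies in the unipotent radical of $H$, and $\Phi^{ss}(1+h)$ is cyclic. Being
cyclic is an open condition, so it holds generically on the divisor. Finally, a cyclic $\Phi$ has only finitely
many stable flags, and general Hodge flags are transverse to all of them.
\end{proof}

We record two consequences of (1). Every $r\in\fX$ lies on an irreducible component on which $\rk N^j$ never
exceeds its value at $r$, for any $j$. Also, two points with generic $WD^{F-ss}$ on the same component have the
same type. The same proof gives the second statement for framed deformation spaces at places not dividing $p$.

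\subsection{The trianguline variety at cyclic points}

A \emph{refinement} of $r\in\fX^{\mathrm{st}}$ is a complete flag $V_\bullet$ which is stable under $\Phi$ and
$N$. It orders the eigenvalues of $\Phi$ as $\varphi_1,\dots,\varphi_n$. By \cite{Be}, refinements correspond to
triangulations $D_\bullet$ of the $(\varphi,\Gamma)$-module $D$ of $r$ over the Robba ring $\mathcal{R}$. A
refinement is \emph{non-critical} if it is transverse to all the Hodge flags. Its parameter is then
\[
\delta_i=\mathrm{unr}(\varphi_i)\prod_\sigma\sigma^{k_{i,\sigma}}.
\]

\begin{lem}\label{spread}
Let $r\in\fX^{\mathrm{st}}$ be cyclic, and let $\delta$ be the parameter of a non-critical refinement.
\begin{enumerate}
\item There are a neighbourhood of $(r,\delta)$ in $\fX^\square\times\cT$ and a closed subspace $X^\triangle$ of
it with the following properties. Its points are the $(r',\delta')$ with $r'$ trianguline of parameter
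$\delta'$. It carries a family of triangulations. Its completed local ring at any point represents the framed
deformations of $r'$ together with its triangulation.
\item Let $\delta^*$ be obtained from $\delta$ by exchanging $k_{i,\sigma}$ and $k_{i+1,\sigma}$, for one pair
$(i,\sigma)$. Then $(r,\delta^*)$ has a neighbourhood containing no $(r',\delta')$ with $r'$ trianguline of
parameter $\delta'$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $\mathrm{Hom}(\mathcal{R}(\delta_i),(D/D_{i-1})[1/t])$ embeds in the $\varphi_i$-eigenspace of $\Phi$
on $V/V_{i-1}$. Since $r$ is cyclic, it is the line spanned by the inclusion of $D_i/D_{i-1}$.

By \cite[Theorem 4.4.5]{KPX}, the cohomology of the universal $(\varphi,\Gamma)$-module twisted by
$\delta_1^{-1}$ is computed by a perfect complex $C^0\to C^1\to C^2$, compatibly with base change. Near
$(r,\delta)$ we may take it to be minimal at that point, so that $C^0$ has rank one. On the zero locus of
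$C^0\to C^1$ we obtain a universal map from $\mathcal{R}(\delta_1)$ to the $(\varphi,\Gamma)$-module. It is
saturated at $(r,\delta)$. After shrinking, it is saturated everywhere and its cokernel is a family of
$(\varphi,\Gamma)$-modules. Repeat this with the cokernel and $\delta_2$, and so on. After $n$ steps we obtain
$X^\triangle$. At each step the submodule with the given parameter is unique, also over Artinian rings. This
proves (1).

For (2), carry out the first $i-1$ steps near $(r,\delta^*)$. By the first paragraph, any map
$\mathcal{R}(\delta_i^*)\to D/D_{i-1}$ lands in $\mathcal{R}(\delta_i)$. It is zero, because
$\delta_i^*/\delta_i$ is a negative power of $\sigma$. So at the $i$th step we have $C^0=0$.
\end{proof}

\begin{prop}\label{normal}
Let $r\in\fX^{\mathrm{st}}$ be cyclic. Order the eigenvalues of $\Phi$ so that $i<j$ whenever
$\varphi_j=q\varphi_i$. The unique $\Phi$-stable flag with this ordering is a refinement. Suppose that it is
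non-critical, with parameter $\delta$. Then $(r,\delta)$ is a normal point of $\Xtri$.

Moreover, given a neighbourhood of $(r,\delta)$ in $\Xtri$, every $r'\in\fX^{\mathrm{st}}$ close enough to $r$
has a non-critical refinement whose parameter $\delta'$ is such that $(r',\delta')$ lies in this neighbourhood.
\end{prop}

\begin{proof}
Let $\mathcal{W}$ be the weight space, of dimension $nd$. Let $X_0$ be the fibre of
$X^\triangle\to\mathcal{W}$ through $x=(r,\delta)$. We first describe $X_0$.

A deformation of a non-critical triangulation with constant weights is de Rham, as in
\cite[Proposition 2.3.4]{BC}, because the weights are strictly decreasing at every embedding. Inertial types do
not deform, so it is semistable. By \cite{Be}, the completion of $X_0$ at $x$ therefore classifies semistable
deformations of $r$ together with a deformation of the refinement.

In any deformation of $(V,\Phi,N)$, the generalized eigenspaces $V_\alpha$ lift to direct summands, and $N$ maps
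the summand for $\alpha$ into the summand for $\alpha/q$. By our choice of ordering, a step of the flag which
meets $V_\alpha$ contains $V_{\alpha/q}$. So every $\Phi$-stable deformation of the flag is stable under $N$. As
$\Phi$ is cyclic, its stable flags are the same as the ordered factorizations of its characteristic polynomial
into linear factors.

It follows that, near $x$, the space $X_0$ is finite and flat over $\fX^{\mathrm{st}}$, and \'etale over the
general points. By Lemma \ref{pst}, $X_0$ is reduced of dimension $n^2+dn(n-1)/2$. The map
$X_0\to\fX^{\mathrm{st}}$ is open at $x$. This will give the last assertion, once we know that $X^\triangle$ and
$\Xtri$ agree near $x$.

Let $\mathfrak{b}\subset\mathrm{End}(D)$ be the $(\varphi,\Gamma)$-module of endomorphisms preserving the
triangulation, and put $h^i=\dim H^i(\mathfrak{b})$. Obstruction theory presents
$\hat{\mathcal{O}}_{X^\triangle,x}$ with $n^2-h^0+h^1$ generators and at most $h^2$ relations. By the Euler
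characteristic formula \cite[Theorem 2.3.11]{KPX},
\[
n^2-h^0+h^1-h^2=n^2+dn(n+1)/2=\dim X_0+\dim\mathcal{W}.
\]
Hence $X^\triangle$ is a local complete intersection near $x$, and it is flat over $\mathcal{W}$.

We now show that its singular locus has codimension at least two at $x$. At a singular point
$H^2(\mathfrak{b})\neq0$. So $H^2(\mathcal{R}(\delta'_i/\delta'_j))\neq0$ for some $i<j$, which means that
$\delta'_i/\delta'_j=\varepsilon\prod\sigma^{m_\sigma}$ with all $m_\sigma\geq0$
\cite[Proposition 6.2.8]{KPX}. These characters form a discrete set. So, near $x$, each irreducible component of
the singular locus lies over a smooth hypersurface of $\mathcal{W}$, on which one difference of weights is
constant.

Suppose that such a component passes through $x$ and has codimension one in $X^\triangle$. Its intersection with
$X_0$ is cut out in it by $nd-1$ equations. This intersection therefore contains an irreducible component of
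$X_0$. But $X_0$ is reduced and $X^\triangle$ is flat over $\mathcal{W}$, so $X^\triangle$ is smooth at a general
point of every component of $X_0$. This is a contradiction. By Serre's criterion, $X^\triangle$ is normal at $x$.

By flatness over $\mathcal{W}$, the points with regular parameter are Zariski dense in $X^\triangle$ near $x$. So
$X^\triangle\subset\Xtri$ there. The trianguline points with regular parameter form a dense Zariski open subset
of $\Xtri$ \cite[\S2.2]{BHS1}, so Lemma \ref{spread} gives the opposite inclusion.
\end{proof}

\subsection{A computation in rank two}

The next lemma is used only for Theorem \ref{second}.

\begin{lem}\label{ranktwo}
Let $D'$ be a crystalline $(\varphi,\Gamma)$-module of rank two with regular weights, equipped with a
non-critical triangulation for which $\varphi_2=q\varphi_1$. Suppose that $D'$ is not split. Let $R$ be the
versal deformation ring of $D'$ with its triangulation, and let $\mathfrak{w}\subset R$ be the ideal where the
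weights are constant.

Over $R/\mathfrak{w}$ the deformation is semistable. Let $a\in R/\mathfrak{w}$ be the off-diagonal entry of $N$
in an eigenbasis of $\Phi$, and put $b=\varphi_2-q\varphi_1\in R/\mathfrak{w}$. If $M^+$ is an $R$-module which
is flat over the completed weight space, then $M=M^+/\mathfrak{w}M^+$ satisfies
\[
\ker(a\mid M)=bM,\qquad\ker(b\mid M)=aM.
\]
\end{lem}

\begin{proof}
We have $\eta:=\delta_1/\delta_2=\varepsilon\prod\sigma^{m_\sigma}$, where
$m_\sigma=k_{1,\sigma}-k_{2,\sigma}-1\geq0$. The inclusion $\mathcal{R}(\eta)\subset\mathcal{R}(\varepsilon)$
induces isomorphisms on cohomology, because no Sen weight of the quotient is zero. By Tate duality, the pairing
\[
H^1(\mathcal{R})\times H^1(\mathcal{R}(\eta))\to H^2(\mathcal{R}(\eta))\simeq E
\]
is perfect. The group $H^2(\mathfrak{b})$ is the cokernel of cup product with the extension class of $D'$. This
class is non-zero, so $H^2(\mathfrak{b})=0$. Also $h^0(\mathfrak{b})=1$. Hence $R$ is regular of dimension
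$3d+1$.

The ring $R/\mathfrak{w}$ parametrizes the two Frobenius eigenvalues, the entry $a$, and the $d$ Hodge lines. One
of the Hodge lines is normalized by rescaling the eigenbasis. The only relation is $ab=0$. So
\[
R/\mathfrak{w}\simeq E[[a,b,z_1,\dots,z_d]]/(ab),
\]
which has embedding dimension $d+2$. It follows that $2d-1$ of the $2d$ weight coordinates form part of a regular
system of parameters of $R$. The quotient by them is a power series ring $E[[a,b,z_1,\dots,z_d]]$. In it, the
remaining weight coordinate is $ab$ times a unit.

Let $M'$ be the quotient of $M^+$ by these $2d-1$ coordinates. By flatness $ab$ is injective on $M'$, and
$M=M'/abM'$. Both equalities follow.
\end{proof}

\section{Changing the monodromy operator}

We begin with two lemmas which compare classical and finite slope forms at one place. Let
$v\in S_p\setminus\Sigma$, and take $U_v$ to be the Iwahori subgroup. A superscript $+$ denotes the objects
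attached to $\Sigma\cup\{v\}$, with the same data at the other places.

The Jacquet module of a locally algebraic representation is the classical Jacquet module twisted by the highest
weight \cite[Proposition 4.3.6]{E1}. So the eigenvectors in $\cM$ or $\cM_\infty$ for the commutative Bernstein
subalgebra of the Iwahori--Hecke algebra give points of $\cE^+$ or $\cZ^+$. We write the eigencharacters of this
subalgebra as ordered $n$-tuples of Frobenius eigenvalues.

\begin{lem}\label{allref}
Let $z\in\cZ$, and suppose that its component $r$ at $v$ is general. Then every refinement of $r$ occurs as an
eigencharacter on the $z$-eigenspace.
\end{lem}

\begin{proof}
Consider the pairs formed by a semistable representation and the ordering given by one of its refinements. They
form a Zariski closed subset of the product of $\mathbb{G}_m^n$ with the spectrum of the semistable deformation
ring, with $p$ inverted, because the flag variety is proper. At every Taylor--Wiles level, this subset contains
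the support of the classical forms, by \cite{C}.

The spaces of classical forms are direct sums of Iwahori--Hecke modules of dimension at most $n!$, on each of which
the deformation ring acts by a character. So the $n!$-th power of the ideal of this subset annihilates all of
them. It therefore annihilates the patched module, as in \cite[Lemma 4.17]{CEGGPS}. Hence some refinement of $r$
occurs at $z$.

Since $r$ is general, $N$ links every pair of eigenvalues with ratio $q$. So any two refinements are joined by a
sequence of exchanges of adjacent eigenvalues whose ratio is not $1$ or $q^{\pm1}$. The intertwining operator for
such an exchange is an isomorphism between the two eigenspaces.
\end{proof}

\begin{lem}\label{classical}
Let $z$ be a point of $\cE^+$ or $\cZ^+$ whose component at $v$ is a pair $(r,\delta)$ as in Lemma \ref{spread}.
Then every generalized eigenvector at $z$ whose weight at $v$ is exactly that of $\delta$ is locally algebraic at
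$v$.
\end{lem}

\begin{proof}
Such a vector $u$ is a highest weight vector for the Lie algebra at $v$. Its weight $\lambda$ is the highest weight
of $\xi_v$. For each simple root $\alpha=(i,\sigma)$, the vector
$X_{-\alpha}^{\langle\lambda,\alpha^\vee\rangle+1}u$ is a generalized eigenvector in the Jacquet module, at the
point obtained from $z$ by replacing $\delta$ with $\delta^*$.

By Lemma \ref{spread}(2), together with (E3) or (P1), this point is not on the eigenvariety. So all these vectors
vanish. They generate the maximal submodule of the Verma module. Hence $u$ generates the finite-dimensional module
of highest weight $\lambda$, and so it is locally algebraic.
\end{proof}

From now on $y\notin\Sigma$ and $U_y$ is good. Write the space in (P1) as $X_y\times\cY$.

\begin{thm}\label{cross}
Let $C_1$ and $C_2$ be irreducible components of $X_y$ which meet, and let $Y$ be an irreducible component of
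$\cY$. If $C_1\times Y$ is automorphic, then so is $C_2\times Y$.
\end{thm}

\begin{proof}
\emph{Step 1: $\Sigma=\emptyset$ and $U_y$ is the Iwahori subgroup.} Here $X_y=\fX^{\mathrm{st}}$ is
Cohen--Macaulay, so its local rings are connected in codimension one. We may therefore assume that $C_1$ and $C_2$
meet in codimension one. Choose $r\in C_1\cap C_2$ as in Lemma \ref{pst}(3), and choose $\delta$ as in Proposition
\ref{normal}. A small neighbourhood of $(r,\delta)$ meets exactly one irreducible component $X$ of $\Xtri$. By the
same proposition, this neighbourhood contains points $(r_i,\delta^{(i)})$ for $i=1,2$, where $r_i\in C_i$ is general
and $\delta^{(i)}$ is the parameter of a non-critical refinement of $r_i$.

Choose $z\in Y$ lying on no other component of $\cY$. Then $(r_1,z)\in\cZ$, so $(r_1,\delta^{(1)},z)\in\cZ^+$ by Lemma
\ref{allref}. The only component of $\Xtri\times\cY$ through this point is $X\times Y$. By (P1) we have
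$X\times Y\subset\cZ^+$. In particular $(r_2,\delta^{(2)},z)\in\cZ^+$.

By Lemma \ref{classical}, an eigenvector at this point is locally algebraic at $y$. The smooth part of its character
is unramified, so it gives a non-zero Iwahori-fixed vector. Thus $(r_2,z)\in\cZ$. This point lies only on
$C_2\times Y$, so $C_2\times Y$ is automorphic.

\emph{Step 2: $\Sigma=\emptyset$.} We use base change and the Khare--Wintenberger method. By (P2), each automorphic
component is finite over $S_\infty$ and of the same dimension. So it meets the zero locus of $\mathfrak{a}$. Hence
$C_1\times Y$ contains the point attached to a classical cusp form $\Pi_1$.

Choose a soluble CM extension $L'/L$, linearly disjoint from the field cut out by $\bar\rho$ and $\zeta_p$, over which
all the points of $X_y$ become semistable. Then (TW) holds over $L'$. Patch over $L'$, with Iwahori level above $y$, and
with a level elsewhere at which the base change of $\Pi_1$ occurs. The local components of this base change are generic.
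By \cite{C} and its counterpart \cite{C0} for $l\neq p$, it defines a smooth point of the new product of deformation
spaces. So it lies on a unique component $\prod_{y'|y}C_{1,y'}\times Y'$, and this component is automorphic. Restriction
to $L'$ maps $C_1$ into each $C_{1,y'}$, and it maps the local factors of $Y$ into those of $Y'$.

For each $y'|y$, choose a component $C_{2,y'}$ containing the restriction of $C_2$. It meets $C_{1,y'}$. Applying Step 1
at each $y'$ in turn, we find that $\prod C_{2,y'}\times Y'$ is automorphic. By (P2), the polarized global deformation
ring over $L'$ with these local components is finite over $\mathcal{O}_E$, and all of its $\Qpbar$-points are automorphic.

Now consider the polarized global deformation ring over $L$ with the local components of $C_2\times Y$. It is finite over
the previous ring by \cite[Lemma 1.2.3]{BLGGT}. It has Krull dimension at least one by \cite[Proposition 1.5.1]{BLGGT}. So
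it has a $\Qpbar$-point $\rho_2$. This point is automorphic over $L'$. By soluble descent \cite[Lemma 2.2.2]{BLGGT}, it
comes from a conjugate self-dual cusp form $\Pi_2$ over $L$, which descends to $G$ by \cite{La}.

At each $v\in S$ other than $y$, the parameters of $\Pi_{1,v}$ and $\Pi_{2,v}$ are generic, and their Galois
representations lie on the same component. So they have the same type, and $\Pi_{2,v}^{U_v}\neq0$. Also
$\Pi_{2,y}^{U_y}\neq0$, because $U_y$ is good. Hence $\rho_2$ defines a point of $\cZ$. It is a smooth point lying on
$C_2\times Y$, so this component is automorphic.

\emph{Step 3: $\Sigma$ is arbitrary.} Choose a point $(r_1,z)\in C_1\times Y$ as in (P3), lying on no other component. Let
$z_0$ be obtained from $z$ by forgetting the characters at $\Sigma$. Consider the patched module which is classical at all
places, with the weight of $z$ and Iwahori level at $\Sigma$. Its support contains $(r_1,z_0)$. By (P1) and Step 2, it
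contains $(r_2,z_0)$ for every $r_2\in C_2$.

Apply Lemma \ref{allref} at each place of $\Sigma$. The refinements prescribed by $z$ occur in the eigenspace at
$(r_2,z_0)$, so $(r_2,z)\in\cZ$. Take $r_2$ to lie on no other component of $X_y$. Then (P1) shows that $C_2\times Y$ is
automorphic.
\end{proof}

\begin{cor}\label{constant}
Every point $f\in\cE$ satisfying (TW) lies on an irreducible component of $\cE$ on which $\rk N_z^j\leq\rk N_f^j$ for all
$z$ and $j$.
\end{cor}

\begin{proof}
Let $C_1\times Y$ be an automorphic component through $f$. By Lemma \ref{pst}, the representation $\rho_f|_{G_{L_y}}$ lies
on a component $C_2$ of $X_y$ on which these rank inequalities hold. By Theorem \ref{cross}, $C_2\times Y\subset\cZ$. By
(P2), the zero locus of $\mathfrak{a}$ in $C_2\times Y$ is contained in $\cE$, and it has dimension at least $\dim\cE$ at
$f$. So it contains an irreducible component of $\cE$ through $f$.
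\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a good $U_y$ with $\pi_f^{U_y}\neq0$. Hypothesis (TW) implies that $\rho_f$ is irreducible, so $f\in\cE$. By
Proposition \ref{specialize} and Corollary \ref{constant}, the representation $\rho_f|_{G_{L_y}}$ is de Rham, and $\pi_f$
has finite length and the same irreducible subquotients as $I(W_f)$. By (\ref{zel}), these are the $\cL^{-1}(W')$ with
$W_f\preceq W'$. Among such $W'$, the quantity $\sum_j\rk N^j$ is minimal exactly when $W'\simeq W_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By Proposition \ref{specialize}(2), every irreducible subquotient of $\pi_f$ has Iwahori-fixed vectors. So it is enough to
determine $\pi_f^{U_y}$ for $U_y$ the Iwahori subgroup. Let $A$ be the completed local ring of $\cE$ at $f$, and let $M$ be
the completed stalk of $\cM$. Then $A$ is reduced and $M$ is torsion-free.

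Over $A$, the operator $\Phi$ is diagonalizable. Let $J$ be the set of pairs $j=(\alpha,\beta)$ of its eigenvalues such that
$b_j:=\beta-q\alpha$ vanishes at $f$. For $j\in J$, let $a_j\in A$ be the entry of $N$ which maps the $\beta$-eigenline to the
$\alpha$-eigenline. Then $a_jb_j=0$, and all the other entries of $N$ vanish. Put $J_0=\{j\in J:a_j(f)=0\}$.

By (E2), the centre of the Iwahori--Hecke algebra acts on $M$ through the symmetric functions of the eigenvalues of $\Phi$. So
$M$ is the direct sum of eigenspaces $M_w$, indexed by the orderings $w$ of these eigenvalues. Suppose that two orderings differ
by exchanging adjacent eigenvalues. Then there are $A$-linear intertwining maps in both directions between the two eigenspaces.
Up to a unit, their composites are $b_j$ if the exchanged pair is $j\in J$, and are $1$ otherwise.

Therefore $M_w$ depends, up to isomorphism, only on the set $P$ of pairs $(\alpha,\beta)\in J$ for which $w$ places $\beta$
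before $\alpha$. We write it as $M_P$. For $j\notin P$ we have maps
\[
u_j:M_P\to M_{P\cup\{j\}},\qquad u'_j:M_{P\cup\{j\}}\to M_P,\qquad u'_ju_j=b_j,\quad u_ju'_j=b_j.
\]
By Proposition \ref{specialize}(1), at a general point of any component of $\cE$, the representation $W_z$ is generic and only its
refinements occur as orderings. Since $M$ is torsion-free, it follows that
\begin{equation}\label{generic}
\text{if $j\in P$, then $a_jM_P=0$ and $b_j$ is injective on $M_P$.}
\end{equation}
In particular $M_P=0$ unless $P\subset J_0$.

We claim that, for $P\subset J_0$ and $j\in J_0\setminus P$, the map $u_j$ induces an isomorphism
\begin{equation}\label{claim}
M_P/a_jM_P\simeq M_{P\cup\{j\}}.
\end{equation}
The pairs in $J$ form a disjoint union of paths. So there is an ordering $w$ with set $P$ in which the two members of $j$ are
adjacent. Since $P\subset J_0$, this ordering is a refinement of $\rho_f|_{G_{L_y}}$. By hypothesis it is non-critical. Let $M^+$ be
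the completed stalk of $\cM^+$ at the corresponding point; it is zero if the point is not on $\cE^+$. By (E1), $M^+$ is flat over the
weight space at $y$. By Lemma \ref{classical}, its fibre over this weight space is $M_P$.

The space $\cE^+$ is reduced. So by (E3) and Lemma \ref{spread}(1), the triangulation extends over its completed local ring. Consider
the rank two subquotient which corresponds to $j$. At the closed point it is crystalline, because $a_j(f)=0$. It is not split, because
the flag remains transverse to the Hodge flags when the two members of $j$ are exchanged. Lemma \ref{ranktwo} therefore gives
\[
\ker(a_j\mid M_P)=b_jM_P,\qquad\ker(b_j\mid M_P)=a_jM_P.
\]
By (\ref{generic}), the map $u'_j$ is injective, and its image lies in $\ker(a_j\mid M_P)=u'_ju_jM_P$. So $u_j$ is surjective. Its
kernel is $\ker(b_j\mid M_P)=a_jM_P$. This proves (\ref{claim}).

Let $\bar M$ be the fibre of $M$ at $f$, and put $m=\dim\bar M_\emptyset$. By (\ref{claim}), the Hecke module $\bar M$ is generated by
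$\bar M_\emptyset$. Moreover $\bar M_w$ has dimension $m$ if $w$ is a refinement of $W_f$, and is zero otherwise.

Choose an ordering $w_0$ with $P=\emptyset$ in which the eigenvalues of each segment of $W_f$ are consecutive. For $j\notin J_0$ we have
$u_j=0$. So the Iwahori--Hecke algebra of the Levi subgroup attached to the segments acts on $\bar M_{w_0}$ through the corresponding
twisted Steinberg character. Let $Q$ be the module induced from this character. Each refinement of $W_f$ occurs in $Q$ exactly once, and no
other ordering occurs. Frobenius reciprocity gives a surjection $Q^{\oplus m}\to\bar M$. By counting dimensions, it is an isomorphism.

Finally, the dual of $I(W_f)^{U_y}$ has the same eigencharacters as $Q$, each with multiplicity one. It is generated by its
$w_0$-eigenline, because the socle of $I(W_f)$ is the generic constituent and $w_0$ occurs in that constituent. The same argument identifies
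this dual with $Q$. Hence $\pi_f\simeq I(W_f)^{\oplus m}$.
\end{proof}

\end{document}
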